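\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\DkS}{\textnormal{\textsf{Densest $k$-Subgraph}}}
\newcommand{\DkC}{\textnormal{\textsf{Dense $k$-Coloring}}}
\newcommand{\WGP}{\textnormal{\textsf{$(r,h)$-Graph Partitioning}}}
\newcommand{\BCS}{\textnormal{\textsf{Maximum Bounded-Crossing Subgraph}}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\BPTIME}{\mathsf{BPTIME}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lin}{\operatorname{Lin}}
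\newcommand{\im}{\operatorname{im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lset}{\mathcal{L}}
\newcommand{\rset}{\mathcal{R}}
\newcommand{\sset}{\mathcal{S}}
\newcommand{\pset}{\mathcal{P}}
\newcommand{\event}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Hardness of Densest $k$-Subgraph and Related Problems\\ without the Low-Degree CSP Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every constant $\eps>0$, Densest $k$-Subgraph on $N$-vertex graphs has no efficient $2^{(\log N)^{1-\eps}}$-approximation algorithm unless $\NP\subseteq\DTIME(n^{\poly\log n})$. Only a constant factor was previously ruled out under this assumption. The same reduction excludes the factor $N^{1/(\log\log N)^{12}}$ unless $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$. The reduction is deterministic and does not use the PCP theorem.

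Chuzhoy, Dalirrooyfard, Grinberg and Tan obtained hardness $2^{(\log N)^{\eps}}$, for some $\eps\le 1/2$, from their Low-Degree CSP Conjecture. We show that this conjecture is false unless $\mathsf P=\NP$. We also prove hardness $2^{(\log N)^{1-\eps}}$ for the other three problems in their paper, assuming only that $\NP\not\subseteq\BPTIME(n^{\poly\log n})$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the hardness of approximating \DkS{} under standard worst-case assumptions. Chuzhoy, Dalirrooyfard, Grinberg and Tan \cite{CDGT} approached this question through a conjecture on $2$-CSP's, from which they derived hardness of \DkS{} and of three related problems. We prove larger hardness factors for all four problems, assuming only that $\NP$ has no quasi-polynomial time algorithms. We also give an efficient algorithm for the problem that they conjectured to be hard. We first discuss each result together with the earlier work on it, and then describe the techniques.

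\paragraph{Densest $k$-Subgraph.}
Here one seeks $k$ vertices of an $N$-vertex graph that span as many edges as possible. Bhaskara et al.\ \cite{BCCFV} achieve approximation factor $O(N^{1/4+\eps})$. Lower bounds have mostly relied on strong assumptions. Some are average-case assumptions \cite{Feige,AAMMW}. Khot \cite{Khot} excluded an approximation scheme unless $\NP$ has randomized subexponential-time algorithms. Manurangsi \cite{Man17} excluded the factor $N^{1/(\log\log N)^c}$ under the Exponential Time Hypothesis (ETH). ETH was refuted in October 2026 (see \cite{MIT}). The revised form of his theorem \cite{Man26} excludes the factor $2^{(\log N)^{1-\eps}}$ under Almost-ETH, which asserts that 3SAT has no $O(2^{n^{1-\delta}})$-time algorithm for any $\delta>0$. Recently Rashkovits \cite{Ras}, building on OpenAI's work on Uniform Sparsest Cut \cite{OAI}, obtained $\NP$-hardness of approximation within some constant factor, and Czupor \cite{Czu} did so by another reduction. The main theorem of \cite{CDGT} excludes the factor $2^{(\log N)^{\eps}}$ for some $0<\eps\le1/2$, assuming their conjecture and $\mathsf P\ne\NP$. Our main result is the following.

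\begin{theorem}\label{thm:main}
Let $N$ denote the number of vertices of the input graph.
\begin{enumerate}
\item Unless $\NP\subseteq\DTIME(n^{\poly\log n})$, \DkS{} has no efficient $2^{(\log N)^{1-\eps}}$-approximation algorithm, for any constant $0<\eps<1$.
\item Unless $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$, it has no efficient $N^{1/(\log\log N)^{12}}$-approximation algorithm.
\end{enumerate}
\end{theorem}

The first part matches, in both the factor and the assumption, the hardness that parallel repetition gives for Label Cover \cite{Raz}. The second part recovers a factor of the form lost with ETH, under an assumption much weaker than Almost-ETH.

The reduction takes super-polynomial time, so we do not obtain $\NP$-hardness of these factors. We also do not obtain a factor $N^{\Omega(1)}$. Unlike those of \cite{Man17,Man26}, our yes-instances do not contain a $k$-clique. This is unavoidable in the first part, since such instances can be approximated in quasi-polynomial time \cite{FS}.

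\paragraph{The Low-Degree CSP Conjecture.}
A bipartite $2$-CSP is \emph{$d$-to-$d$} if, in each constraint, each value of either variable is compatible with at most $d$ values of the other. The conjecture of \cite{CDGT} concerns such instances of size $n$, with $d=2^{(\log n)^\eps}$. It asserts that, for some $0<\eps\le1/2$, it is $\NP$-hard to tell value at least $1/2$ from value at most $2^{-64(\log n)^{1/2+\eps}}$. Minzer and Zheng \cite{MZ} list it as an open problem. We prove the following.

\begin{theorem}\label{thm:csp}
There is an efficient deterministic algorithm that, given a $d$-to-$d$ bipartite $2$-CSP of size $n$ and value at least $1/2$, where $2\le d\le n$, satisfies a $2^{-O(\sqrt{\log n\cdot\log d})}$ fraction of its constraints.
\end{theorem}

For the conjectured $d$, the exponent is $O((\log n)^{1/2+\eps/2})$. So the gap problem is in $\mathsf P$ for every $\eps$, and the conjecture implies $\mathsf P=\NP$. In particular, the two hypotheses of the main theorem of \cite{CDGT} cannot both hold.

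\paragraph{Coloring, Partitioning and Crossings.}
The other problems of \cite{CDGT} are \DkC, \WGP{} and \BCS; they are defined in Section \ref{sec:prelim}. For these, \cite{CDGT} exclude the factor $2^{(\log N)^\eps}$ for some $\eps>0$, assuming the conjecture and $\NP\not\subseteq\BPTIME(n^{O(\log n)})$. We replace their quasi-polynomial reduction from \DkS{} by a polynomial one, and obtain the following.

\begin{theorem}\label{thm:others}
Unless $\NP\subseteq\BPTIME(n^{\poly\log n})$, none of these three problems has an efficient $2^{(\log N)^{1-\eps}}$-approximation algorithm, for any constant $0<\eps<1$.
\end{theorem}

\subsection{An Overview of the Techniques}

\paragraph{An Exponential-Size Reduction.}
It is $\NP$-hard to decide whether a system of homogeneous linear equations on matrices over $\F_p$ has a solution of rank one. Consider a bipartite graph whose right vertices are all the matrices. A left vertex is a pair of polynomials: a matrix $v(t)$ of degree below $4K$, and a vector $a(t)$ of degree below $K$. Its neighbors are the matrices $v(t)+z+a(t)\otimes y$, where $t$ and $y$ are arbitrary and $z$ is in the span of the equations. A nonzero solution defines a hyperplane of right vertices. If the solution has rank one, this hyperplane contains the neighborhoods of a $p^{-5K}$ fraction of the left vertices. If it has larger rank, the fraction is at most $p^{-6K}$. Fourier analysis shows that, when there is no rank-one solution, no set of density $1/p$ does much better than $p^{-6K}$. This creates a gap of $p^{\Omega(1)}$ from a problem that has no gap.

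\paragraph{Reducing the Size.}
We keep only the vectors that lie in certain subspaces of polylogarithmic dimension, which are specified by \emph{views}. The usual obstacle is that a solution may take all vectors from a small, poorly expanding set of views. Our views are built from chains of subspaces $H_h\subseteq H_{h-1}\otimes\F_p^2$, all of one dimension $s$. As $t$ varies, each $H_h$ moves linearly relative to $H_{h-1}$, inside a random space of dimension slightly above $s$. A global linear functional then has degree $O(\log n)$ in $t$, so the intended solution loses little. However, a right vertex records the subspaces and not their bases. Given the larger space, the subspaces at $6K$ values of $t$ are nearly independent. This lets us remove the layers of the chain one at a time, extending Fourier coefficients from the view to the whole space. We use an $\ell_2$ bound to keep the loss per layer to a constant factor and a small additive term.

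\paragraph{Related Techniques.}
Feige \cite{Feige} connected \DkS{} to random-looking constraint systems. Khot's quasi-random PCP \cite{Khot} is the closest precursor of our proof: it starts from a homogeneous algebraic problem, plants a hyperplane, and decodes Fourier coefficients. Hair and Sahai \cite{HS} adapt it to a densest sub-hypergraph problem, with a reduction running in time $\exp(2^{\tilde O(\sqrt{\log n})})$. Constraints given by low-rate codes appear in the integrality gaps of \cite{BCGVZ}. Tables of linear functionals on subspaces, their agreement tests, and rank-one noise come from the work on $2$-to-$2$ games \cite{KMS,DKKMS,BKS}; Claim \ref{clm:agree} is an easy statement of that type, and we prove it directly. Our chains are the tensor trains of numerical linear algebra \cite{Ose}. Forgetting their bases resembles Kilian's randomization of branching programs \cite{Kil}, and we check the equations by a form of sum-check \cite{LFKN}. The algorithm of Theorem \ref{thm:csp} follows the ball-growing and random-walk approach to Unique Games \cite{Tre,ABS}.

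\paragraph{Organization.}
Section \ref{sec:prelim} contains definitions and two standard lemmas. Theorems \ref{thm:main}, \ref{thm:csp} and \ref{thm:others} are proved in Sections \ref{sec:hard}, \ref{sec:csp} and \ref{sec:others}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{General Notation}

Logarithms are binary, $[T]=\{1,\dots,T\}$, and ``efficient'' means polynomial-time. We write $e_G(S)$ for the number of edges of $G$ with both ends in $S$. Random choices are uniform unless stated otherwise.

Let $\F=\F_p$ for a prime $p$, and let $\chi(x)=e^{2\pi i x/p}$. All vector spaces are finite-dimensional. For a function $f$ on an $\F$-vector space $U$, and $\lambda$ in the dual space $U^*$, let $\hat f(\lambda)=\Ex_{x\in U}[f(x)\chi(-\lambda(x))]$. The set of $s$-dimensional subspaces of $U$ is $\Gr(s,U)$. A fixed nonzero functional vanishes on a random member of $\Gr(s,U)$ with probability at most $p^{-s}$.

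Norms are taken with the counting measure: $\|c\|_q=(\sum_x|c(x)|^q)^{1/q}$. For $c\ge0$, the \emph{truncation} $[c]_\theta$ is obtained by replacing all values below $\theta$ with $0$.

\subsection{Problem Definitions}

The input to each problem includes a simple unweighted graph $G$.
\begin{itemize}
\item \DkS: maximize $e_G(S)$ subject to $|S|=k$. The optimum is $\opt(G,k)$.
\item \DkC: partition $V(G)$ into sets $S_i$ of size $k$, maximizing $\sum_ie_G(S_i)$. Here $k$ divides $|V(G)|$.
\item \WGP: choose $r$ vertex-disjoint subgraphs with at most $h$ edges each, maximizing their total number of edges.
\item \BCS: find a subgraph with the most edges among those whose crossing number is at most a given bound.
\end{itemize}
The \emph{value} of a $2$-CSP is the largest fraction of its constraints that one assignment satisfies. As in \cite{CDGT}, its \emph{size} is the number of variables plus the total size of the truth tables.

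\subsection{Auxiliary Lemmas}

\begin{lemma}\label{lem:grass}
Let $f$ map $\Gr(j,E)$ to a Hilbert space, and let $j+b\le\dim E$. Then
\[\Ex_{Y\in\Gr(j+b,E)}\big\|\Ex_{H\in\Gr(j,Y)}f(H)-\Ex f\big\|^2\le p^{-b}\cdot\Ex\|f\|^2 .\]
\end{lemma}
\begin{proof}
We may argue coordinate by coordinate. The averaging operators compose and preserve means, so it suffices to treat $b=1$ and $j\geq 1$. Let $e=\dim E$ and $\langle x\rangle=(p^x-1)/(p-1)$. The adjacency matrix $M$ of the Grassmann graph on $\Gr(j,E)$ has second eigenvalue $p^2\langle j-1\rangle\langle e-j-1\rangle-1$ \cite[Theorem 9.3.3]{BCN}. The averaging operator followed by its adjoint is $(M+\langle e-j\rangle I)/(\langle e-j\rangle\langle j+1\rangle)$. Its second eigenvalue is $p\langle j\rangle\langle e-j-1\rangle/(\langle j+1\rangle\langle e-j\rangle)\le1/p$.
\end{proof}

Let $T=6K$, fix distinct $t_1,\dots,t_T\in\F$, and let $w_i=\prod_{j\ne i}(t_i-t_j)^{-1}$. Let $X$ be an $\F$-vector space. A tuple $(x_1,\dots,x_T)\in X^T$ is \emph{consistent} if $x_i=\pi(t_i)$ for all $i$, for some polynomial $\pi$ of degree below $2K$ with coefficients in $X$. For $c_1,\dots,c_T:X\to\mathbb R$, let
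\[\Psi(c_1,\dots,c_T)=\sum_{(x_1,\dots,x_T)\text{ consistent}}\ \prod_{i=1}^Tc_i(x_i).\]

\begin{lemma}\label{lem:rs}
The following hold.
\begin{enumerate}
\item Vectors $x_1,\dots,x_T\in\F^m$ form a consistent tuple iff $\sum_iw_i\,x_i\cdot v(t_i)=0$ for all $v\in\F^m[t]$ of degree below $4K$. In particular, consistent tuples satisfy $\sum_iw_ix_i=0$.
\item $|\Psi(c_1,\dots,c_T)|\le\prod_i\|c_i\|_3\le\prod_i\|c_i\|_2$.
\item If $c_i\ge0$ and $\|c_i\|_2\le1$ for all $i$, then replacing every $c_i$ by $[c_i]_\theta$ decreases $\Psi$ by at most $T\theta^{1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lagrange interpolation, $\sum_iw_ig(t_i)=0$ whenever $\deg g\le T-2$. This gives one direction of the first part, and counting dimensions gives the other. For the second part, split $[T]$ into three blocks of size $2K$. Restriction to a block is a bijection from the consistent tuples to $X^{2K}$. Now apply H\"older's inequality with exponents $(3,3,3)$. The third part follows from the second, multilinearity, and the bound $\|c_i-[c_i]_\theta\|_3^3\le\theta$.
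\end{proof}

\section{Hardness of Densest $k$-Subgraph}\label{sec:hard}

\subsection{The Main Reduction}

Both parts of Theorem \ref{thm:main} come from one reduction, with different choices of the field.

\begin{theorem}\label{thm:red}
There is a deterministic algorithm that receives a 3CNF formula $\varphi$ of sufficiently large size $n$ and a prime $p\ge n$. In time $p^{O(\log^{11}n)}$, it outputs a graph $G$ with at least $p$ vertices, an integer $k$, and a number $R>0$. If $\varphi$ is satisfiable, then $\opt(G,k)\ge R$. Otherwise, $\opt(G,k)<R/p^{1/13}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N=|V(G)|$, so $\log p\le\log N\le O(\log p\cdot\log^{11}n)$. A prime of a prescribed magnitude can be found in time $\poly(p)$. For the first part, take $\log p=\Theta((\log n)^{11/\eps})$. Then $(\log N)^{1-\eps}=o(\log p)$, so the approximation algorithm would decide 3SAT in quasi-polynomial time. For the second part, fix any $\delta>0$ and take $\log p=\Theta(n^\delta)$. Then $\log\log N=\Omega(\log n)$, and so $\log N/(\log\log N)^{12}=o(\log p)$. The approximation algorithm would decide 3SAT in time $2^{O(n^{2\delta})}$.
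\end{proof}

The main work is to construct a bipartite graph that is a nearly perfect sampler when $\varphi$ is unsatisfiable, and a poor one otherwise.

\begin{theorem}\label{thm:bip}
Given $\varphi$ and $p$ as above, one can compute in time $p^{O(\log^{11}n)}$ a bipartite graph $G_0$ with sides $\lset,\rset$, where $|\rset|\ge p$, and positive integers $\Delta$ and $T=\Theta(\log n)$, such that the following hold.
\begin{itemize}
\item If $\varphi$ is satisfiable, then there is a set of at least $p^{-11T/12}|\lset|/4$ vertices of $\lset$, each of degree at least $\Delta/2$, that has at most $2|\rset|/p$ neighbors in total.
\item If $\varphi$ is unsatisfiable, then for every $F:\rset\to[0,1]$ with mean $\mu$,
\[\Big(\Ex_{u\in\lset}\big[\deg_F(u)^T\big]\Big)^{1/T}\le O(\mu+T/p),\qquad\text{where }\deg_F(u)=\frac1\Delta\sum_{u'\sim u}F(u').\]
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:red}]
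Let $k_1=\lceil p^{-11T/12}|\lset|/4\rceil$ and $k_2=\lfloor2|\rset|/p\rfloor$. We balance the sides as in \cite[Appendix A]{CDGT}. Replace each vertex of $\lset$ by $k_2$ copies, each vertex of $\rset$ by $k_1$ copies, and each edge by a complete bipartite graph. This is $G$. Set $k=2k_1k_2$ and $R=k_1^2k_2\Delta/2$.

If $\varphi$ is satisfiable, take all copies of $k_1$ of the promised left vertices and of their neighbors. These are at most $k$ vertices, and they span at least $R$ edges.

Suppose $\varphi$ is unsatisfiable, and let $|S|=k$. Let $\alpha:\lset\to[0,1]$ and $F:\rset\to[0,1]$ give the fraction of the copies of each vertex that lie in $S$. Then $\sum_u\alpha(u)\le2k_1$, and $F$ has mean $\mu\le4/p$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_u\alpha(u)\deg_F(u)\le(2k_1)^{1-1/T}|\lset|^{1/T}\cdot O(\mu+T/p)\le O\big(k_1p^{11/12}(\mu+T/p)\big).
\end{equation}
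Hence $e_G(S)=k_1k_2\Delta\sum_u\alpha(u)\deg_F(u)\le O(Tp^{-1/12})\cdot R<R/p^{1/13}$, as $T=O(\log p)$.
\end{proof}

The same graph gives hardness of Minimum $k$-Union, where one must choose $k$ sets from a family so that their union is smallest. Take the neighborhoods of the left vertices of degree at least $\Delta/2$, with $k=k_1$. The optimum is at most $2|\rset|/p$ if $\varphi$ is satisfiable. Otherwise it is $\Omega(p^{-11/12}|\rset|)$, by (\ref{eq:holder}). So Theorem \ref{thm:main} holds for this problem too, with $N$ the input size.

\subsection{Proof of Theorem \ref{thm:bip}}

The first three steps construct $G_0$, and the last two analyze it.

\subsubsection{Step 1: A Rank-One Problem}

Transform $\varphi$ into an equisatisfiable instance of Positive 1-in-3-SAT \cite{Sch}. After padding, its variables are numbered $1,\dots,2^\ell-1$, with $\ell=\Theta(\log n)$. Consider the following homogeneous linear equations on a matrix $M$ over $\F$, indexed by $\{0,\dots,2^\ell-1\}$:
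\[M_{ij}=M_{ji},\qquad M_{ii}=M_{0i},\qquad M_{0i}+M_{0j}+M_{0l}=M_{00}\ \text{ for each clause }\{i,j,l\}.\]
A rank-one solution is a multiple of $xx^{\top}$, where $x\neq0$ and $x_i^2=x_0x_i$. So $x_0\ne0$, and the values $x_i/x_0\in\{0,1\}$ form a satisfying assignment. Conversely, a satisfying assignment $x$, extended by $x_0=1$, gives the solution $xx^\top$. Thus a rank-one solution exists iff $\varphi$ is satisfiable. Identify the indices with $\{0,1\}^\ell$. By choosing a basis of the equations and padding with zeros, we can write the system as
\begin{equation}\label{eq:system}
\sum_{\alpha,\beta\in\{0,1\}^\ell}\Phi_q[\alpha,\beta]\,M_{\alpha\beta}=0\qquad\text{for all }q\in\{0,1\}^{2\ell}.
\end{equation}
We use the following parameters throughout this section:
\[K=14\ell,\qquad T=6K,\qquad b=30T^2,\qquad s=4bT,\qquad\theta=p^{-6T},\qquad L=\theta^{-2}.\]
Since $p\ge n$ and $n$ is large, $p$ exceeds any fixed polynomial in $\ell$.

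Next we break (\ref{eq:system}) into small steps. Let $W_0=\F^s$ and $W_h=W_{h-1}\otimes\F^2$, and let $e_0,e_1$ be the standard basis of $\F^2$. We denote the standard basis vectors of $W_h$ by pairs $(\gamma,w)\in[s]\times\{0,1\}^h$. Define $\Phi\in W_{4\ell}^*$ by
\[\Phi(\gamma,\ q\,\alpha_1\beta_1\cdots\alpha_\ell\beta_\ell)=\Phi_q[\alpha,\beta].\]
Let $Z_j=W_{2\ell+2j}\otimes W_j\otimes W_j$ for $0\le j\le\ell$, and let $Z_{\ell+1}=W_\ell\otimes W_\ell$. Define linear maps $\iota_j:Z_j\to Z_{j+1}$ by
\begin{align*}
\iota_j(x\otimes y\otimes z)&=\sum_{\alpha,\beta\in\{0,1\}}(x\otimes e_\alpha\otimes e_\beta)\otimes(y\otimes e_\alpha)\otimes(z\otimes e_\beta)\qquad(0\le j<\ell),\\
\iota_\ell(x\otimes y\otimes z)&=\Phi(x)\cdot y\otimes z.
\end{align*}
Let $Z=Z_1\oplus\dots\oplus Z_{\ell+1}$, and define $\Gamma:Z_0\oplus\dots\oplus Z_\ell\to Z$ by
\[\Gamma(z_0,\dots,z_\ell)=(\iota_0z_0-z_1,\ \dots,\ \iota_{\ell-1}z_{\ell-1}-z_\ell,\ \iota_\ell z_\ell).\]
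A functional $\sigma=(\sigma_1,\dots,\sigma_{\ell+1})\in Z^*$ is \emph{valid} if $\sigma\circ\Gamma=0$. Its \emph{rank} is the rank of $\sigma_{\ell+1}$ as a bilinear form on $W_\ell\times W_\ell$.

\begin{observation}\label{obs:rank}
If $\varphi$ is satisfiable, then some valid $\sigma$ has rank $1$. Otherwise, every nonzero valid $\sigma$ has rank at least $2$.
\end{observation}
\begin{proof}
Validity means that $\sigma_j=\sigma_{j+1}\iota_j$ for $1\le j\le\ell$, and $\sigma_1\iota_0=0$. So the map $\sigma\mapsto\tau=\sigma_{\ell+1}$ is a linear bijection from the valid functionals to the forms $\tau$ with $\tau\iota_\ell\cdots\iota_0=0$. The map $\iota_\ell\cdots\iota_0$ sends the basis vector $(\gamma,q)\otimes\gamma'\otimes\gamma''$ to $\sum_{\alpha,\beta}\Phi_q[\alpha,\beta]\,(\gamma',\alpha)\otimes(\gamma'',\beta)$. The condition on $\tau$ is therefore that each of its $s^2$ blocks, indexed by $(\gamma',\gamma'')$, solves (\ref{eq:system}). A rank-one solution can be placed in a single block. Conversely, a nonzero block of a rank-one $\tau$ has rank one.
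\end{proof}

\subsubsection{Step 2: Views}

\begin{definition}[Chains and Views]
A \emph{chain} of height $h$ is a sequence $H_0,\dots,H_h$, where $H_0=W_0$ and $H_i\in\Gr(s,H_{i-1}\otimes\F^2)$; thus $H_i\subseteq W_i$. A \emph{view} $\omega$ consists of three chains $P,Q,Q'$, of heights $4\ell,\ell,\ell$. Its $6\ell$ \emph{layers} are $P_1,\dots,P_{4\ell},Q_1,\dots,Q_\ell,Q'_1,\dots,Q'_\ell$, in this order.
\end{definition}

A random view is obtained by choosing the layers at random one after another. A view defines subspaces $C_j,D_j\subseteq Z_j$:
\begin{align*}
D_j&=P_{2\ell+2j}\otimes Q_j\otimes Q'_j&&(0\le j\le\ell),\\
C_j&=(P_{2\ell+2j-2}\otimes\F^2\otimes\F^2)\otimes(Q_{j-1}\otimes\F^2)\otimes(Q'_{j-1}\otimes\F^2)&&(1\le j\le\ell),\\
C_{\ell+1}&=Q_\ell\otimes Q'_\ell.
\end{align*}
Let $D(\omega)=\bigoplus_jD_j$ and $U(\omega)=\bigoplus_jC_j\subseteq Z$. The dimension of $U(\omega)$ is $m=16\ell s^3+s^2=O(\ell^{10})$. We have $\iota_jD_j\subseteq C_{j+1}$ for all $j$, and $D_j\subseteq C_j$ for $j\ge1$. Hence $\Gamma(D(\omega))\subseteq U(\omega)$.

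A \emph{label} of $\omega$ is a functional $\lambda\in U(\omega)^*$. It is \emph{valid} if it vanishes on $\Gamma(D(\omega))$. Its \emph{rank} is that of its last component, as a bilinear form on $Q_\ell\times Q'_\ell$.

\begin{observation}\label{obs:detect}
Let $\sigma\in Z^*$ be nonzero, let $\omega$ be a random view, and let $\lambda=\sigma|_{U(\omega)}$. Then $\Pr[\lambda=0]<\theta$. If $\varphi$ is unsatisfiable, then also $\Pr[\lambda\text{ is valid and has rank at most }1]<\theta$.
\end{observation}
\begin{proof}
Let $X$ be any space. A functional that is nonzero on $H_{i-1}\otimes\F^2\otimes X$ is nonzero on $H_{i-1}\otimes\F^2\otimes x$ for some $x\in X$. So it vanishes on $H_i\otimes X$ with probability at most $p^{-s}$. We apply this layer by layer. A nonzero functional on $Z_j$ then vanishes on $D_j$ (on $C_{\ell+1}$, if $j=\ell+1$) with probability at most $6\ell p^{-s}<\theta$. This proves the first assertion. Applied to a nonzero component of $\sigma\circ\Gamma$, it also proves the second assertion when $\sigma$ is not valid.

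If $\sigma$ is valid, then $\tau=\sigma_{\ell+1}$ has rank at least $2$, by Observation \ref{obs:rank}. Fix a two-dimensional space of functionals of the form $\tau(\cdot,y)$. Up to scaling it has $p+1$ nonzero members, and each vanishes on $Q_\ell$ with probability at most $\ell p^{-s}$. If none does, then $\tau$ has rank at least $2$ on $Q_\ell\times W_\ell$. Repeating this for $Q'_\ell$, we get that $\lambda$ has rank at most $1$ with probability at most $2(p+1)\ell p^{-s}<\theta$.
\end{proof}

\subsubsection{Step 3: Curves and the Graph}

\begin{definition}[Pencils and Curves]
A \emph{pencil} consists of a subspace $Y\in\Gr(s+b,\F^{2s})$ and a $2s\times s$ matrix $A(t)=A^0+tA^1$, where all columns of $A^0$ and $A^1$ lie in $Y$. A \emph{curve} consists of one pencil for each of the $6\ell$ layers. A value $t\in\F$ is \emph{regular} for the curve if all its matrices $A(t)$ have rank $s$.
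\end{definition}

Let $A_1(t),A_2(t),\dots$ be the matrices that a curve assigns to the layers of one chain. Identify $\F^{2s}$ with $\F^s\otimes\F^2$. Define the \emph{frames} $B_h(t):\F^s\to W_h$ by
\[B_0(t)=I_s,\qquad B_h(t)=(B_{h-1}(t)\otimes I_2)\,A_h(t).\]
The entries of $B_h(t)$ have degree at most $h$ in $t$. For regular $t$ the frames are injective, and their images form a view $\omega(t)$. Substituting the frames into the definitions of the spaces $C_j$ gives a map $B(t):\F^m\to Z$, with entries of degree at most $6\ell$. For regular $t$, it is an isomorphism onto $U(\omega(t))$. We call $\lambda\circ B(t)$ the \emph{coordinates} of a label $\lambda$ of $\omega(t)$.

We can now define $G_0$. The set $\rset$ consists of all triples $(t,\omega,x)$, where $t\in\F$, $\omega$ is a view, and $x\in U(\omega)$. A vertex $u\in\lset$ consists of a curve, a polynomial $v\in\F^m[t]$ of degree below $4K$, and a polynomial $a\in\F^s[t]$ of degree below $K$. Let $\hat a(t)\in W_\ell$ be the image of $a(t)$ under the frame of $Q_\ell$. The neighbors of $u$ are the triples
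\begin{equation}\label{eq:nbr}
\big(t,\ \omega(t),\ B(t)v(t)+\Gamma z+\hat a(t)\otimes y\big),\qquad t\text{ regular},\quad z\in D(\omega(t)),\quad y\in Q'_\ell,
\end{equation}
where $Q'_\ell$ is the last layer of $\omega(t)$. A triple that arises several times contributes one edge. Let $\Delta=p^{1+(\ell+1)s^3+s}$, so that each regular $t$ has $\Delta/p$ choices of $(z,y)$. A vertex is described by $O(Km+\ell s^2)=O(\ell^{11})$ field elements, and $\dim Z=2^{O(\ell)}$. So $G_0$ can be built in time $p^{O(\ell^{11})}$.

\subsubsection{Step 4: Satisfiable Formulas}

Let $\sigma$ be valid, with $\sigma_{\ell+1}=\xi\otimes\xi'\neq0$. Let $\rset'=\{(t,\omega,x)\in\rset:\sigma(x)=0\}$. By Observation \ref{obs:detect}, $|\rset'|\le(1/p+\theta)|\rset|\le2|\rset|/p$.

Call $t$ \emph{good} for a curve if it is regular and $\omega(t)$ satisfies $Q_1\cap(W_0\otimes e_0)=0$. For a random curve, a fixed $t$ fails to be regular with probability at most $6\ell p^{-b}$. If it is regular, then $Q_1$ is uniformly distributed. The space $W_0\otimes e_0$ has fewer than $p^s/(p-1)$ one-dimensional subspaces, and each lies in $Q_1$ with probability at most $p^{-s}$. So $t$ is good with probability at least $1-2/p$. By Markov's inequality, at least half of the curves have $p-4$ or more good values.

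Let $\lset'$ consist of the left vertices that have such a curve, and for which $a\ne0$ and the polynomials $\sigma(B(t)v(t))$ and $\xi(\hat a(t))$ are zero. For a fixed curve, these are at most $4K+6\ell$ linear conditions on $v$, and at most $K+\ell$ on $a$. The latter have nonzero solutions, since $sK>K+\ell$. As $5K+7\ell=11T/12$, we get $|\lset'|\ge p^{-11T/12}|\lset|/4$. For $u\in\lset'$, the functional $\sigma$ vanishes on all three summands in (\ref{eq:nbr}), so all neighbors of $u$ lie in $\rset'$.

It remains to bound the degree of $u\in\lset'$. At least $p-4-K\ge p/2$ values $t$ are good and have $a(t)\ne0$. We claim that, for each of them, the map $(z,y)\mapsto\Gamma z+\hat a(t)\otimes y$ is injective. Let $(z,y)$ be in its kernel, so that $\iota_0z_0=z_1\in D_1$. Suppose $z_0\ne0$. Then there are functionals $f,g$ such that $y_0=(f\otimes\mathrm{id}\otimes g)z_0\ne0$. Applying $(f\otimes e_0^*\otimes e_0^*)\otimes\mathrm{id}\otimes(g\otimes e_0^*)$ to $\iota_0z_0$ shows that $y_0\otimes e_0\in Q_1$, which is impossible for good $t$. So $z_0=0$. The equations $z_{j+1}=\iota_jz_j$ now give $z=0$, and then $y=0$. Hence $u$ has degree at least $\Delta/2$.

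\subsubsection{Step 5: Unsatisfiable Formulas}

Fix distinct $t_1,\dots,t_T\in\F$. A \emph{table} $c$ gives a weight $c(\omega,\lambda)\ge0$ to each label $\lambda$ of each view $\omega$, so that $\|c(\omega,\cdot)\|_2\le1$ for all $\omega$. For $\sigma\in Z^*$, let $\bar c(\sigma)=\Ex_\omega[c(\omega,\sigma|_{U(\omega)})]$. The \emph{value} of $T$ tables is
\[\val(c_1,\dots,c_T)=\Ex_{\text{curve}}\Big[\one[\text{all $t_i$ are regular}]\cdot\Psi\big(c_1(\omega(t_1),\cdot),\dots,c_T(\omega(t_T),\cdot)\big)\Big],\]
where labels are identified with their coordinates. The next theorem says that nonzero labels contribute to the value only when some global functional is heavy.

\begin{theorem}\label{thm:decode}
Let $c_1,\dots,c_T$ be tables with $\bar c_i(\sigma)<\theta$ for all $i$ and all nonzero $\sigma\in Z^*$. Then
\[\val(c_1,\dots,c_T)\le2^T\Big(\prod_i\bar c_i(0)+p^{-T}\Big).\]
\end{theorem}

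We postpone its proof to Section \ref{sec:decode}, and first finish the proof of Theorem \ref{thm:bip}. Let $\varphi$ be unsatisfiable, and let $F:\rset\to[0,1]$ have mean $\mu$. Write $F_{t,\omega}(x)=F(t,\omega,x)$. Let $\mu_t(\omega)$ be the mean of $F_{t,\omega}$, and let $\mu_t=\Ex_\omega[\mu_t(\omega)]$. For $u\in\lset$, let $f_t(u)$ be the average of $F$ at the triple (\ref{eq:nbr}) over $z$ and $y$; set $f_t(u)=0$ if $t$ is not regular. Then $\deg_F(u)\le\frac1p\sum_tf_t(u)$.

\begin{claim}\label{clm:moment}
$\Ex_u\big[\prod_if_{t_i}(u)\big]\le2^T\big(\prod_i\mu_{t_i}+p^{-2K}\prod_i\mu_{t_i}^{2/3}+2p^{-T}\big)$.
\end{claim}
\begin{proof}
Let $c_i(\omega,\lambda)=|\hat F_{t_i,\omega}(w_i\lambda)|$ if $\lambda$ is valid, and $0$ otherwise. Every value of $c_i(\omega,\cdot)$ is at most $\mu_{t_i}(\omega)$. By Parseval's identity, so is $\|c_i(\omega,\cdot)\|_2^2$. Thus $c_i$ is a table, and $\|c_i(\omega,\cdot)\|_3\le\mu_{t_i}(\omega)^{2/3}$.

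Fix a curve for which all $t_i$ are regular, and let $\omega_i=\omega(t_i)$. Expand each $F_{t_i,\omega_i}$ in characters, writing the frequency as $w_i\lambda_i$. Averaging over $z$ leaves only valid labels $\lambda_i$. Averaging over $y$ leaves only those that vanish on $\hat a(t_i)\otimes Q'_\ell$. By Lemma \ref{lem:rs}, averaging the product over $v$ leaves only the tuples with consistent coordinates. Therefore
\[\Ex_{v,a}\Big[\prod_if_{t_i}(u)\Big]\le\sum_{(\lambda_i)\text{ consistent}}\ \Pr_a\big[\forall i:\ \lambda_i\text{ vanishes on }\hat a(t_i)\otimes Q'_\ell\big]\cdot\prod_ic_i(\omega_i,\lambda_i).\]
We split this sum in two, and average each part over the curve.

The first part contains the tuples in which all $\lambda_i$ have rank at most $1$. Its average is at most the value of the tables $c_i(\omega,\lambda)\cdot\one[\operatorname{rank}\lambda\le1]$. By Observation \ref{obs:detect}, Theorem \ref{thm:decode} applies to them. It gives the bound $2^T(\prod_i\mu_{t_i}+p^{-T})$.

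Now consider a tuple in which some $\lambda_i$ has rank at least $2$. In coordinates, the last components of the labels are the values of an $s\times s$ polynomial matrix of degree below $2K$. Some $2\times2$ minor of this matrix is a nonzero polynomial of degree below $4K$. So at least $K$ of the labels have rank at least $2$. The values of $a$ at $K$ points are independent and uniform, so the probability above is at most $p^{-2K}$. By Lemma \ref{lem:rs}, the second part is at most $p^{-2K}\prod_i\mu_{t_i}(\omega_i)^{2/3}$. The average of this bound is $p^{-2K}$ times the value of the tables $\mu_{t_i}(\omega)^{2/3}\cdot\one[\lambda=0]$. By Observation \ref{obs:detect}, Theorem \ref{thm:decode} applies again. With Jensen's inequality, it bounds this value by $2^T(\prod_i\mu_{t_i}^{2/3}+p^{-T})$.
\end{proof}

Let $\Sigma=\sum_tf_t(u)$. If $\Sigma\ge2T$, then the sum of $\prod_if_{t_i}(u)$ over all ordered tuples of distinct $t_i$ is at least $(\Sigma-T)^T\ge(\Sigma/2)^T$. So, for every $u$,
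\[\deg_F(u)^T\le\Big(\frac{2T}p\Big)^T+\Big(\frac2p\Big)^T\sum_{t_1,\dots,t_T\text{ distinct}}\ \prod_if_{t_i}(u).\]
We apply Claim \ref{clm:moment} to each tuple. Since $\Ex_t[\mu_t]=\mu$, $\Ex_t[\mu_t^{2/3}]\le\mu^{2/3}$ and $2K=T/3$, we obtain
\[\Ex_u\big[\deg_F(u)^T\big]\le(2T/p)^T+4^T\Big(\mu^T+(p^{-1/3}\mu^{2/3})^T+2p^{-T}\Big).\]
Finally, $p^{-1/3}\mu^{2/3}\le\mu+1/p$. Taking $T$-th roots completes the proof of Theorem \ref{thm:bip}.

\subsection{Proof of Theorem \ref{thm:decode}}\label{sec:decode}

We remove the layers one at a time, using the following lemma. Let $E=\F^{2s}$, let $X$ be an $\F$-vector space, and let $0\le r\le p^T$. For a subspace $H\subseteq E$, let $\Lambda(H)=X\times(H^*)^r$. An element $\sigma\in\Lambda(E)$ has a restriction $\sigma|_H\in\Lambda(H)$, which keeps the $X$-component and restricts the $r$ functionals.

\begin{lemma}\label{lem:layer}
For all $i\in[T]$ and $H\in\Gr(s,E)$, let $c_i(H,\cdot):\Lambda(H)\to\mathbb R_{\ge0}$ satisfy $\|c_i(H,\cdot)\|_2\le1$. Let $c'_i$ be the truncation at $\theta$ of the function $\sigma\mapsto\Ex_H[c_i(H,\sigma|_H)]$ on $\Lambda(E)$. Then $\|c'_i\|_2\le1+1/T$. Moreover, for a random pencil $(Y,A)$ and $H_i=\im A(t_i)$,
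\[\Ex\Big[\one[\forall i:\dim H_i=s]\cdot\Psi\big(c_1(H_1,\cdot),\dots,c_T(H_T,\cdot)\big)\Big]\le2\Psi(c'_1,\dots,c'_T)+p^{-T},\]
where each $\lambda\in H_i^*$ is identified with its coordinates $\lambda\circ A(t_i)$.
\end{lemma}

We prove the lemma in Section \ref{sec:layer}. To apply it, define a \emph{$g$-view} to be a choice of the first $g$ layers of a view. For each layer $H_h$ that has not been chosen, put $H_h=H_{h-1}\otimes\F^2$, with frame $B_h(t)=B_{h-1}(t)\otimes I_2$. The earlier formulas then define $U(\omega)$, labels, coordinates and tables for $g$-views. They also define a value $\val_g$, which involves only the first $g$ pencils. We have $\val_{6\ell}=\val$. The unique $0$-view has $U=Z$, and $\val_0=\Psi$.

Let a $g$-view $\omega$ extend a $(g-1)$-view $\omega'$ by the layer $H_h$. Each summand $C_j$ contains at most one layer of each chain as a factor. So, after reordering factors,
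\[U(\omega')=U_0\oplus\big((H_{h-1}\otimes\F^2)\otimes U_1\big),\qquad U(\omega)=U_0\oplus(H_h\otimes U_1).\]
Here $U_0$ is the sum of the summands that involve no layer of height $h$ or more from this chain. The space $U_1$ is the direct sum, over the other summands, of the products of their remaining factors. Both depend only on $\omega'$, and $r=\dim U_1\le\dim Z\le p^T$.

Let $c_1,\dots,c_T$ be tables on $g$-views. Let $c'_i(\omega',\cdot)$ be the truncation at $\theta$ of the function $\sigma\mapsto\Ex_{H_h}[c_i(\omega,\sigma|_{U(\omega)})]$ on $U(\omega')^*$. This definition does not involve frames. Now fix the first $g-1$ pencils, so that all $t_i$ are regular for them. Their frames at $t_i$ identify $U_0^*$, $H_{h-1}\otimes\F^2$ and $U_1$ with a fixed space $X$, with $E$, and with $\F^r$, respectively. Under these identifications, the frame of $H_h$ is $A(t_i)$, where $(Y,A)$ is the $g$-th pencil. This is the setting of Lemma \ref{lem:layer}. The norm bound of the lemma, in any bases, shows that $c''_i=c'_i/(1+1/T)$ is a table on $(g-1)$-views. We average its main inequality over the first $g-1$ pencils. As $2(1+1/T)^T\le6$, we get
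\[\val_g(c_1,\dots,c_T)\le6\val_{g-1}(c''_1,\dots,c''_T)+p^{-T}.\]

Starting from the given tables, we repeat this $6\ell$ times. We obtain functions $c_i^0$ on $Z^*$ with
\[\val(c_1,\dots,c_T)\le6^{6\ell}\big(\Psi(c^0_1,\dots,c^0_T)+p^{-T}\big).\]
Each step averages over a layer and then only decreases weights. So the function truncated in the last step is at most $\bar c_i$. It follows that $c_i^0(0)\le\bar c_i(0)$, and that $c_i^0(\sigma)=0$ for $\sigma\ne0$. Thus $\Psi(c^0_1,\dots,c^0_T)\le\prod_i\bar c_i(0)$. Since $6^{6\ell}\le2^T$, Theorem \ref{thm:decode} follows.

\subsection{Proof of Lemma \ref{lem:layer}}\label{sec:layer}

We first pass to short lists of functionals, and show that $H_1,\dots,H_T$ behave like independent subspaces of $Y$. We then show that consistent functionals from the lists extend to consistent functionals on $E$. Once they are extended, the coordinates no longer matter, and we can average over the $H_i$.

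\subsubsection{Step 1: Short Lists}

Two distinct elements of $\Lambda(E)$ have the same restriction to a random $H$ with probability at most $p^{-s}$. So, for every subset $\pset$ of the support of $c'_i$,
\[\theta^2|\pset|\le\sum_{\sigma\in\pset}c'_i(\sigma)^2\le\Ex_H\Big[\sum_{\sigma\in\pset}c_i(H,\sigma|_H)^2\Big]\le1+|\pset|^3p^{-s}.\]
This is impossible for $|\pset|=2L$. Hence the support has fewer than $2L$ elements, and $\|c'_i\|_2^2\le1+8L^3p^{-s}\le1+1/T$. This proves the norm bound.

From now on we keep $c_i'$ fixed, and replace each $c_i(H,\cdot)$ by its truncation at $\theta$. By Lemma \ref{lem:rs}, this decreases the left side of the desired inequality by at most $T\theta^{1/3}$. Each $c_i(H,\cdot)$ now has support of size at most $L$.

For $j\in[r]$, let $\sset_{ij}(H)\subseteq H^*$ be the set of $j$-th functionals of the elements of this support. Define the set of \emph{popular} functionals
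\[\pset_{ij}=\big\{\sigma\in E^*:\ \Pr\nolimits_H[\sigma|_H\in\sset_{ij}(H)]\ge p^{-b}\big\}.\]
As above, every $\pset\subseteq\pset_{ij}$ satisfies $p^{-b}|\pset|\le L+|\pset|^3p^{-s}$. This is impossible for $|\pset|=2Lp^b$, so $|\pset_{ij}|<2Lp^b\le p^{2b}$. We call $\lambda\in\sset_{ij}(H)$ \emph{explained} if it is the restriction of a member of $\pset_{ij}$.

\subsubsection{Step 2: The Distribution of the Subspaces}

In this step $Y$ is fixed. The $s$ columns of $A(t)$ are independent random \emph{lines} $y(t)=y^0+ty^1$, with $y^0,y^1\in Y$. Call a tuple $\vec H=(H_1,\dots,H_T)\in\Gr(s,Y)^T$ \emph{generic} if the annihilators $H_i^\perp\subseteq Y^*$ are linearly independent. Equivalently, the map $Y\to\bigoplus_iY/H_i$ is onto. Let $\Lin(\vec H)$ be the space of lines with $y(t_i)\in H_i$ for all $i$. Let $\event^g$ be the event that all $\im A(t_i)$ have dimension $s$ and form a generic tuple.

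\begin{claim}\label{clm:generic}
The probability that all $A(t_i)$ have rank $s$, while $\event^g$ fails, is at most $2^Tp^{bT-s}$.
\end{claim}
\begin{proof}
In this case there are a set $I\subseteq[T]$ of size $w\ge2$ and nonzero $z_i\in Y^*$, for $i\in I$, with $z_i\circ A(t_i)=0$ and $\sum_{i\in I}z_i=0$. Choose $I$ as small as possible. Then every linear relation among the $z_i$ has equal coefficients.

For a fixed $I$ there are at most $p^{(s+b)(w-1)}$ such families $(z_i)$. For a fixed family, the $w$ linear conditions $z_i(y^0+t_iy^1)=0$ on a line are independent. Indeed, for a dependency with coefficients $\gamma_i$, both $(\gamma_i)$ and $(\gamma_it_i)$ would be constant, so all $\gamma_i$ would be $0$. Hence all $s$ columns satisfy the conditions with probability $p^{-sw}$. The union bound gives $p^{b(w-1)-s}$ for each $I$.
\end{proof}

We compare the pencil with the following \emph{ideal experiment}. Choose $H_1,\dots,H_T\in\Gr(s,Y)$ independently. If the tuple is not generic, abort. Otherwise, choose the columns of $A$ independently from $\Lin(\vec H)$. Abort unless $\im A(t_i)=H_i$ for all $i$.

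\begin{claim}\label{clm:ideal}
Every matrix $A$ for which $\event^g$ holds is at most twice as likely in a random pencil with subspace $Y$ as in the ideal experiment.
\end{claim}
\begin{proof}
For generic $\vec H$, the space $\Lin(\vec H)$ has codimension $bT$ in the space of lines. So the ratio of the two probabilities is $|\Gr(s,Y)|^T\cdot p^{-bTs}$. We have $|\Gr(s,Y)|\le p^{bs}\prod_{i\ge1}(1-p^{-i})^{-1}\le p^{bs}(1+2/p)$, and $(1+2/p)^T\le2$.
\end{proof}

\subsubsection{Step 3: Extending the Functionals}

We define two bad events.
\begin{itemize}
\item $\event_1$: event $\event^g$ holds, and for some $j\in[r]$ there are $\lambda_i\in\sset_{ij}(H_i)$, not all explained, such that the tuple $(\lambda_i\circ A(t_i))_{i\in[T]}$ is consistent.
\item $\event_2$: for some $j\in[r]$ there are $\sigma_i\in\pset_{ij}$, such that $(\sigma_i\circ A(t_i))_{i\in[T]}$ is consistent, but $(\sigma_i)_{i\in[T]}$ is not.
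\end{itemize}

\begin{claim}\label{clm:e2}
$\Pr[\event_2]\le2rp^{2bT-s}$.
\end{claim}
\begin{proof}
Fix an inconsistent tuple $(\sigma_i)$. There are scalars $\gamma_i$ with $\sum_i\gamma_i\pi(t_i)=0$ for all $\pi$ of degree below $2K$, such that $\sigma=\sum_i\gamma_i\sigma_i\ne0$. If $(\sigma_i\circ A(t_i))$ is consistent, then $\sigma A^0=-(\sum_i\gamma_it_i\sigma_i)A^1$. With probability at least $1-p^{-s}$ we have $\sigma|_Y\ne0$. In that case $\sigma A^0$ is uniform in $\F^s$ and independent of $A^1$. So the equation holds with probability at most $2p^{-s}$. There are at most $rp^{2bT}$ tuples to consider.
\end{proof}

To bound $\Pr[\event_1]$ we use the following agreement statement.

\begin{claim}\label{clm:agree}
For each $H\in\Gr(s,E)$, let $\sset(H)\subseteq H^*$ have size at most $L$. For a subspace $V\subseteq E$ of dimension at least $s$, and $\rho\in V^*$, let $a_V(\rho)=\Pr_{H\in\Gr(s,V)}[\rho|_H\in\sset(H)]$. If $a_E(\sigma)\le p^{-b}$ for all $\sigma\in E^*$, then
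\[\Ex_{Y\in\Gr(s+b,E)}\Big[\max_{\rho\in Y^*}a_Y(\rho)\Big]\le4Lp^{-b/2}.\]
\end{claim}
\begin{proof}
For $x\in H$, let $f(H,x)=\sum_{\lambda\in\sset(H)}\chi(\lambda(x))$, so $|f|\le L$. For nonzero $x\in V$, let $f_V(x)$ be the average of $f(H,x)$ over the $H$ with $x\in H\subseteq V$. Set $f_V(0)=0$. We have
\[a_V(\rho)=\Ex_{H\subseteq V}\Ex_{x\in H}\big[f(H,x)\chi(-\rho(x))\big].\]
Here $x=0$ with probability $p^{-s}$, and otherwise $x$ is uniform in $V\setminus\{0\}$. Hence $|a_V(\rho)-\hat f_V(\rho)|\le2Lp^{-s}$. In particular $|\hat f_E|\le2p^{-b}$, and Parseval's identity gives $\|\hat f_E\|_4^4\le4L^2p^{-2b}$.

Let $g_Y$ be the restriction of $f_E$ to $Y$. For any function $g$ on a vector space,
\[\|\hat g\|_4^4=\Ex_{x,y,z}\big[g(x)\overline{g(y)}\,\overline{g(z)}\,g(y+z-x)\big].\]
Three random vectors of $E$ are within statistical distance $p^{3-s}$ of a random linearly independent triple in $E$. The same is true of three random vectors of a random $Y$. Therefore
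\[\Ex_Y\|\hat g_Y\|_4^4\le4L^2p^{-2b}+4L^4p^{3-s}\le5L^2p^{-2b}.\]
Next, fix $x\ne0$, and apply Lemma \ref{lem:grass} in the quotient $E/\F x$ to the function $H\mapsto f(H,x)$. It gives $\Ex_{Y\ni x}|f_Y(x)-f_E(x)|^2\le L^2p^{-b}$. So $\Ex_Y\Ex_{x\in Y}|f_Y(x)-g_Y(x)|\le Lp^{-b/2}$. Finally,
\[\max_\rho a_Y(\rho)\le2Lp^{-s}+\Ex_{x\in Y}|f_Y(x)-g_Y(x)|+\|\hat g_Y\|_4 .\]
Averaging over $Y$ proves the claim.
\end{proof}

\begin{claim}\label{clm:e1}
$\Pr[\event_1]\le2rTL^T\big(p^{-s}+4Lp^{-b/2}\big)$.
\end{claim}
\begin{proof}
Fix $j$ and the index of an unexplained functional; there are $rT$ choices. For notational convenience let this index be $1$. By Claim \ref{clm:ideal}, at the cost of a factor $2$, we may work in the ideal experiment with a random $Y$.

Fix $Y$ and a generic $\vec H$. Each of the at most $L^T$ tuples with $\lambda_i\in\sset_{ij}(H_i)$ defines a functional
\[y\mapsto\sum_iw_i\lambda_i(y(t_i))\]
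on $\Lin(\vec H)$. If $(\lambda_i\circ A(t_i))$ is consistent, then this functional vanishes on every column of $A$, by Lemma \ref{lem:rs}. For a nonzero functional, that has probability $p^{-s}$. These tuples contribute at most $L^Tp^{-s}$.

It remains to bound the probability, over $Y$ and $\vec H$, that $\vec H$ is generic and some tuple with $\lambda_1$ unexplained defines the zero functional. The map $Y\to\bigoplus_{i\ge2}Y/H_i$ is onto. So we can choose a linear map $\zeta:Y\to Y$, depending only on $Y,H_2,\dots,H_T$, such that $x+(t_i-t_1)\zeta(x)\in H_i$ for all $x\in Y$ and $i\ge2$. Define $\rho\in Y^*$ by
\[\rho(x)=-w_1^{-1}\sum_{i\ge2}w_i\lambda_i\big(x+(t_i-t_1)\zeta(x)\big).\]
For $x\in H_1$, the line $x+(t-t_1)\zeta(x)$ lies in $\Lin(\vec H)$. So, if the functional is zero, then $\lambda_1=\rho|_{H_1}$.

Given $Y,H_2,\dots,H_T$, there are at most $L^T$ possibilities for $\rho$, and $H_1$ is still uniform in $\Gr(s,Y)$. Let $\sset(H)$ be the set of unexplained members of $\sset_{1j}(H)$. These sets satisfy the hypothesis of Claim \ref{clm:agree}: a popular $\sigma$ has $a_E(\sigma)=0$, and any other $\sigma$ has $a_E(\sigma)<p^{-b}$. So the remaining probability is at most $L^T\cdot4Lp^{-b/2}$.
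\end{proof}

\subsubsection{Step 4: Averaging}

For every $i,j,H$ and every explained $\lambda\in\sset_{ij}(H)$, fix an extension $\tilde\lambda\in\pset_{ij}$. Define $\tilde c_i(H,\cdot)$ on $\Lambda(E)$ as follows. For each $(\xi,\lambda^1,\dots,\lambda^r)$ in the support of $c_i(H,\cdot)$ with all $\lambda^j$ explained, give its weight to $(\xi,\tilde\lambda^1,\dots,\tilde\lambda^r)$. All other weights are $0$. Then $\|\tilde c_i(H,\cdot)\|_2\le1$, and $\tilde c_i(H,\sigma)\le c_i(H,\sigma|_H)$.

Suppose that $\event^g$ holds, and that neither $\event_1$ nor $\event_2$ does. Take a tuple of elements of the supports of the $c_i(H_i,\cdot)$ whose coordinates are consistent. All its functionals are explained, since $\event_1$ fails. Their extensions are consistent, since $\event_2$ fails. Distinct tuples have distinct extensions, so
\[\Psi\big(c_1(H_1,\cdot),\dots,c_T(H_T,\cdot)\big)\le\Psi\big(\tilde c_1(H_1,\cdot),\dots,\tilde c_T(H_T,\cdot)\big).\]
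The right side depends on the pencil only through $H_1,\dots,H_T$. For a subspace $V$, let $\tilde c_i^V=\Ex_{H\in\Gr(s,V)}[\tilde c_i(H,\cdot)]$, so $\|\tilde c_i^V\|_2\le1$. By Claim \ref{clm:ideal} and multilinearity, the pencils under consideration contribute at most $2\Ex_Y[\Psi(\tilde c_1^Y,\dots,\tilde c_T^Y)]$.

Lemma \ref{lem:grass} gives $\Ex_Y\|\tilde c_i^Y-\tilde c_i^E\|_2\le p^{-b/2}$. Also, $[\tilde c_i^E]_\theta\le c'_i$. We replace the arguments of $\Psi$ one at a time and then truncate them. By Lemma \ref{lem:rs},
\[\Ex_Y\big[\Psi(\tilde c_1^Y,\dots,\tilde c_T^Y)\big]\le\Psi(\tilde c_1^E,\dots,\tilde c_T^E)+Tp^{-b/2}\le\Psi(c'_1,\dots,c'_T)+T\theta^{1/3}+Tp^{-b/2}.\]
For all other pencils with $\dim H_i=s$ for every $i$, we use $\Psi\le1$ and Claims \ref{clm:generic}, \ref{clm:e2} and \ref{clm:e1}. Including the loss from Step 1, the total additive error is at most
\[3T\theta^{1/3}+2Tp^{-b/2}+2^Tp^{bT-s}+2rp^{2bT-s}+2rTL^T\big(p^{-s}+4Lp^{-b/2}\big).\]
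Recall that $\theta^{1/3}=p^{-2T}$, $r\le p^T$, $L^{T+1}=p^{12T^2+12T}$, $b/2=15T^2$ and $s=4bT$. So the error is at most $p^{-T}$. This completes the proof of Lemma \ref{lem:layer}, and with it the proof of Theorem \ref{thm:main}.

\section{An Algorithm for Low-Degree 2-CSP's}\label{sec:csp}

In this section we prove Theorem \ref{thm:csp}. For a set $U$ of variables, let $\vol(U)$ be the sum of their degrees in the constraint graph. Let
\[J=2\Big\lceil\sqrt{\log n/\log d}\Big\rceil,\qquad\rho=\tfrac14\,d^{-2J}\,4^{-4J}\,(2n)^{-1/J}=2^{-O(\sqrt{\log n\cdot\log d})}.\]

\begin{lemma}\label{lem:ball}
There is an efficient deterministic algorithm whose input is a $d$-to-$d$ bipartite instance of size at most $n$ and value at least $1/4$. It finds a set $U$ of variables with $\vol(U)>0$, and an assignment to $U$ that satisfies at least $\rho\cdot\vol(U)$ of the constraints inside $U$.
\end{lemma}

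To deduce the theorem, we apply the lemma, keep the assignment to $U$, delete $U$ with all incident constraints, and repeat. We stop once more than a quarter of the original constraints have been deleted. Until then, the remaining instance has value at least $1/4$. An iteration deletes at most $\vol(U)$ constraints, so in the end at least a $\rho/4$ fraction is satisfied.

\begin{proof}[Proof of Lemma \ref{lem:ball}]
Discard isolated variables, let $m\le n$ be the number of constraints, and let $\nu(x)=\deg(x)/2m$. Let $x_0,\dots,x_J$ be a random walk in the constraint graph, with $x_0$ drawn from $\nu$. Define
\[g_j(y,x)=\frac{\Pr[x_0=y,\ x_j=x]}{\nu(y)\nu(x)}.\]
The walk carries a value, starting from a given $a_0$. When it crosses a constraint, each of the at most $d$ values compatible with $a_j$ becomes $a_{j+1}$ with probability $1/d$. Any remaining probability goes to a fixed default value.

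A \emph{candidate} is specified by a variable $y$, a value $a$, an index $0\le j<J$, and a threshold $z>0$. Its set is $U=U_j\cup U_{j+1}$, where $U_i=\{x:g_i(y,x)\ge z\}$. The two parts are disjoint, as the graph is bipartite. Each $x\in U_i$ independently receives a value distributed as $a_i$, conditioned on $x_0=y$, $a_0=a$ and $x_i=x$. There are polynomially many distinct candidates, and the distributions can be computed by dynamic programming. Conditional expectations remove the randomness. So it suffices to show that some candidate with $U\neq\emptyset$ satisfies $\rho\cdot\vol(U)$ constraints in expectation.

Fix an optimal assignment $f$. Let $\event_j$ be the event that $f$ satisfies the first $j$ constraints of the walk. Define $h_j$ like $g_j$, with $\event_j$ added to the event in the numerator. If $a=f(y)$, then $x\in U_i$ receives the value $f(x)$ with probability at least $d^{-i}h_i(y,x)/g_i(y,x)$.

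From now on $g_i$ and $h_i$ are evaluated at $(x_0,x_i)$. Fix $j$, average over $y$ drawn from $\nu$ with $a=f(y)$, and integrate over $z>0$. Since $\sum_x\nu(x)g_i(y,x)=1$, this turns $\vol(U)$ into $4m$. A constraint on $x,x'$ joins $U_j$ to $U_{j+1}$ for all $z\le\min\{g_j(y,x),g_{j+1}(y,x')\}$. So the same operation turns the expected number of satisfied constraints into at least
\begin{equation}\label{eq:walk}
2m\,d^{-2J}\cdot\Ex\Big[\one[\event_{j+1}]\cdot\frac{h_{j+1}}{\max\{g_j,g_{j+1}\}}\Big].
\end{equation}

Let $S$ be the walk operator restricted to the constraints that $f$ satisfies. It is self-adjoint in $L^2(\nu)$, and $J$ is even. So $w=\Pr[\event_J]=\langle1,S^J1\rangle\ge\langle1,S1\rangle^J\ge4^{-J}$. By the definitions, each of the random variables $\one[\event_{j+1}]g_{j+1}/h_{j+1}$, $g_{j+1}/g_j$ and $1/g_J$ has mean at most $1$. Also, $g_0\le2m$. Let $\Ex'$ denote expectation conditioned on $\event_J$. Jensen's inequality gives
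\[\Ex'\log\frac{g_{j+1}}{h_{j+1}}\le\log\frac1w,\qquad\Ex'\log\max\Big\{1,\frac{g_{j+1}}{g_j}\Big\}\le\log\frac2w,\qquad\Ex'\log\frac{g_0}{g_J}\le\log\frac{2m}w.\]
By the last bound, some $j<J$ has $\Ex'\log(g_j/g_{j+1})\le\frac1J\log(2m/w)$. Adding the first two bounds to this one yields
\[\Ex'\log\frac{\max\{g_j,g_{j+1}\}}{h_{j+1}}\le\log\frac{2(2m)^{1/J}}{w^3}.\]
By Jensen's inequality again, the expectation in (\ref{eq:walk}) is at least $w^4(2m)^{-1/J}/2$ for this $j$. So (\ref{eq:walk}) is at least $4m\rho$, and the required candidate exists.
\end{proof}

\section{Reductions from Densest $k$-Subgraph to the Other Problems}\label{sec:others}

The next theorem is a polynomial-time counterpart of \cite[Theorem 5.1]{CDGT}. As in that reduction, we overlay many copies of the input graph. The difference is that we place the copies independently.

\begin{theorem}\label{thm:overlay}
Let $\alpha\ge1$ be an increasing function. If \DkC{} or \WGP{} has an efficient $\alpha(N)$-approximation algorithm, then \DkS{} has an efficient randomized $O(\alpha(N^{11})^3)$-approximation algorithm.
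\end{theorem}

We also use \cite[Theorem 6.2]{CDGT}: for increasing $\alpha(N)=o(N)$, an efficient $\alpha(N)$-approximation for \BCS{} yields an efficient $O(\alpha(N)^2\poly\log N)$-approximation for \WGP. Thus a $2^{(\log N)^{1-\eps}}$-approximation for any of the three problems gives a randomized $2^{O((\log N)^{1-\eps})}$-approximation for \DkS. Theorem \ref{thm:others} then follows from Theorem \ref{thm:red}, in the same way as the first part of Theorem \ref{thm:main}.

It remains to prove Theorem \ref{thm:overlay}. Let $(G,k)$ be an instance with $N$ vertices, where $N$ is large and $R=\opt(G,k)\ge1$. Write $\alpha=\alpha(N^{11})$. We may assume that $40\alpha\le N$, since a single edge is an $N^2$-approximation.

\begin{claim}\label{clm:dense}
There is an efficient randomized algorithm that, with probability at least $1-2^{-N}$, finds a nonempty $X\subseteq V(G)$ with $|X|\le360\alpha k$ and $e_G(X)/|X|\ge R/(360\alpha k)$.
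\end{claim}

Given the claim, we repeatedly find $X$ and delete the edges inside it. We stop when the sizes of the sets sum to at least $k$, or no edges remain. The union of the sets has at most $361\alpha k$ vertices. If the optimum ever drops below $R/2$, then the union spans at least $R/2$ edges of $G$. Otherwise it spans at least $R/(720\alpha)$ edges. If the union is smaller than $k$, we pad it. If it is larger, we repeatedly remove a vertex of minimum degree until $k$ remain, which keeps an $\Omega(1/\alpha^2)$ fraction of the edges. This proves Theorem \ref{thm:overlay}.

\begin{proof}[Proof of Claim \ref{clm:dense}]
Let $M=N^{10}$, and let $W$ be a set of $Mk$ vertices. Choose independent random functions $f_1,\dots,f_M:V(G)\to W$. Let $G'$ be the simple graph on $W$ that joins $f_j(u)$ to $f_j(v)$, whenever they are distinct and $uv\in E(G)$.

Let $S$ be an optimal solution. Call $(j,u)\in[M]\times S$ \emph{private} if no other pair in $[M]\times S$ has the image $f_j(u)$. For an edge $uv$ inside $S$, both $(j,u)$ and $(j,v)$ are private with probability $(1-1/|W|)(1-2/|W|)^{|W|-2}\ge1/10$. So, with probability at least $1/20$, this happens for at least $MR/20$ of the $MR$ copies of these edges. They then form $M$ vertex-disjoint subgraphs of $G'$, each with at most $k$ vertices and $R$ edges. In that case \DkC{} on $(G',k)$ has optimum at least $MR/20$. So does \WGP{} on $G'$, with $r=M$ and $h=R$.

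Next we show that, with probability at least $1-2/N^2$, every $U\subseteq W$ with $1\le|U|\le N^2$ satisfies
\begin{equation}\label{eq:sparse}
\sum_{j:\ |f_j^{-1}(U)|\ge2}|f_j^{-1}(U)|\le9|U|.
\end{equation}
If this fails for a set of size $x$, then there are $3x$ disjoint pairs $\{(j,u),(j,v)\}$, all of whose members are mapped into $U$. By the union bound, this has probability at most $|W|^x(MN^2)^{3x}(x/|W|)^{6x}\le N^{-2x}$. Summing over $x$ gives the stated bound.

Assume that both events occur, and run the approximation algorithm on $G'$. For \DkC, some part $U$ of its solution has $|U|=k$ and $e_{G'}(U)\ge R/(20\alpha)$. For \WGP, fewer than $M/(40\alpha)$ of its subgraphs have more than $40\alpha k$ vertices. So the other subgraphs contain at least $MR/(40\alpha)$ edges, on at most $Mk$ vertices. In both cases, some part $U$ has $|U|\le40\alpha k\le N^2$ and $e_{G'}(U)/|U|\ge R/(40\alpha k)$. We have $e_{G'}(U)\le\sum_je_G(f_j^{-1}(U))$. So, by (\ref{eq:sparse}), one of the sets $X=f_j^{-1}(U)$ is as required.

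The algorithm does not need to know $R$. It tries all $h\le|E(G)|$, all parts $U$ and all $j$, over $O(N)$ independent choices of $G'$. Among the resulting nonempty sets of size at most $360\alpha k$, it returns one that maximizes $e_G(X)/|X|$.
\end{proof}

\begin{thebibliography}{DKK{\etalchar{+}}18}
\providecommand{\etalchar}[1]{$^{#1}$}
\small

\bibitem[AAM+11]{AAMMW} N.~Alon, S.~Arora, R.~Manokaran, D.~Moshkovitz and O.~Weinstein. Inapproximability of densest $\kappa$-subgraph from average case hardness. Manuscript, 2011.

\bibitem[ABS15]{ABS} S.~Arora, B.~Barak and D.~Steurer. Subexponential algorithms for Unique Games and related problems. \emph{J. ACM} 62(5), 2015.

\bibitem[BCC+10]{BCCFV} A.~Bhaskara, M.~Charikar, E.~Chlamt\'a\v{c}, U.~Feige and A.~Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. \emph{STOC}, 2010.

\bibitem[BCG+12]{BCGVZ} A.~Bhaskara, M.~Charikar, V.~Guruswami, A.~Vijayaraghavan and Y.~Zhou. Polynomial integrality gaps for strong SDP relaxations of densest $k$-subgraph. \emph{SODA}, 2012.

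\bibitem[BCN89]{BCN} A.~E.~Brouwer, A.~M.~Cohen and A.~Neumaier. \emph{Distance-Regular Graphs}. Springer, 1989.

\bibitem[BKS18]{BKS} B.~Barak, P.~K.~Kothari and D.~Steurer. Small-set expansion in shortcode graph and the 2-to-2 conjecture. arXiv:1804.08662, 2018.

\bibitem[CDGT22]{CDGT} J.~Chuzhoy, M.~Dalirrooyfard, V.~Grinberg and Z.~Tan. A new conjecture on hardness of low-degree 2-CSP's with implications to hardness of densest $k$-subgraph and other problems. arXiv:2211.05906, 2022.

\bibitem[Czu26]{Czu} Czupor. Constant-factor NP-hardness for Densest $k$-Subgraph. 2026. As reported in \cite{Ras}.

\bibitem[DKK+18]{DKKMS} I.~Dinur, S.~Khot, G.~Kindler, D.~Minzer and M.~Safra. Towards a proof of the 2-to-1 games conjecture? \emph{STOC}, 2018.

\bibitem[Fei02]{Feige} U.~Feige. Relations between average case complexity and approximation complexity. \emph{STOC}, 2002.

\bibitem[FS97]{FS} U.~Feige and M.~Seltser. On the densest $k$-subgraph problem. Technical report, Weizmann Institute, 1997.

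\bibitem[HS26]{HS} I.~M.~Hair and A.~Sahai. Deterministic hardness of approximation for SVP in all finite $\ell_p$ norms. arXiv:2604.01451, 2026.

\bibitem[Kho06]{Khot} S.~Khot. Ruling out PTAS for graph min-bisection, dense $k$-subgraph, and bipartite clique. \emph{SIAM J. Comput.} 36(4), 2006.

\bibitem[Kil88]{Kil} J.~Kilian. Founding cryptography on oblivious transfer. \emph{STOC}, 1988.

\bibitem[KMS17]{KMS} S.~Khot, D.~Minzer and M.~Safra. On independent sets, 2-to-2 games, and Grassmann graphs. \emph{STOC}, 2017.

\bibitem[LFKN92]{LFKN} C.~Lund, L.~Fortnow, H.~Karloff and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM} 39(4), 1992.

\bibitem[Man17]{Man17} P.~Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. \emph{STOC}, 2017.

\bibitem[Man26]{Man26} P.~Manurangsi. Almost-polynomial ratio Almost-ETH-hardness of approximating Densest $k$-Subgraph. arXiv:1611.05991v3, 2026.

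\bibitem[MIT26]{MIT} MIT Hardness Group, J.~Brunner, E.~D.~Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem[MZ24]{MZ} D.~Minzer and K.~Z.~Zheng. Near optimal alphabet-soundness tradeoff PCPs. arXiv:2404.07441, 2024.

\bibitem[Ope26]{OAI} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Ose11]{Ose} I.~V.~Oseledets. Tensor-train decomposition. \emph{SIAM J. Sci. Comput.} 33(5), 2011.

\bibitem[Ras26]{Ras} S.~Rashkovits. Constant-factor hardness for Densest $k$-Subgraph from a weighted cut gap. arXiv:2612.14509, 2026.

\bibitem[Raz98]{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27(3), 1998.

\bibitem[Sch78]{Sch} T.~J.~Schaefer. The complexity of satisfiability problems. \emph{STOC}, 1978.

\bibitem[Tre08]{Tre} L.~Trevisan. Approximation algorithms for Unique Games. \emph{Theory of Computing} 4, 2008.

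\end{thebibliography}

\end{document}
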